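# Diffeomorphisms, Isotopies and Symplectic Structures of Conjugate Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct rational projective manifolds which are smoothly isotopic to their complex conjugates in projective space, but are not symplectically deformation equivalent to them. More generally, for each abelian variety $A$ of CM type and each $n\ge 13$ there is a rational $n$-fold $X$ whose conjugates $X^\sigma$, $\sigma\in\operatorname{Aut}\mathbb C$, are all diffeomorphic, while the symplectic deformation class of $X^\sigma$ determines $A^\sigma$. We also find simply connected threefolds with arbitrarily many conjugates that are diffeomorphic and symplectically inequivalent.

&nbsp;

Can conjugation change the symplectic structure of a projective manifold while preserving its diffeomorphism type, its Chern classes and its polarization ("Dif=Symp")? Can it do so while preserving the smooth isotopy class of a projective embedding ("Iso=Symp")? We show that both things happen, for complex conjugation as well as for other automorphisms of $\mathbb C$. Our examples are simply connected and have torsion-free homology.

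Kharlamov and Kulikov [KK1], [KK2] separated a surface from its complex conjugate by showing that no homeomorphism reverses its canonical class. This gave them cuspidal curves which are diffeomorphic to their conjugates but have different braid monodromy. The obstruction there is topological, and these curves are not isotopic. The same is true of the known ways to distinguish Galois conjugates, by the fundamental group [Se], by an intersection lattice [Sh], or by the cohomology algebra [Ch], [Sr]. On the other hand, Ruan [R] distinguished diffeomorphic threefolds by counting holomorphic curves, but his threefolds are not conjugate (see [Sa] for a survey). Conjugate varieties have the same counts of curves meeting algebraic cycles, so these numbers cannot separate them. To our knowledge, no diffeomorphic conjugates with the same Chern classes and polarization were known to be symplectically inequivalent.

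We use the following terminology. All Kähler forms on a projective manifold are joined by paths of Kähler forms. A *symplectic equivalence* $X\to X'$ is a diffeomorphism which pulls back a Kähler form of $X'$ to a form joined to a Kähler form of $X$ by a path of symplectic forms. The cohomology class may vary along the path. If $\sigma$ is complex conjugation, then $X^\sigma=\overline X$, and a symplectic equivalence between $X$ and $\overline X$ is the same as one between $(X,\omega)$ and $(X,-\omega)$. An abelian variety $A$ is of *CM type* if $\operatorname{End}(A)\otimes\mathbb Q$ contains a commutative semisimple algebra of dimension $2\dim A$.

Two known facts will be used repeatedly.

**(F1)** *Let $M,M'$ be closed oriented simply connected smooth 6-manifolds with torsion-free homology. Any isomorphism of their integral cohomology rings which respects the orientation, $w_2$ and $p_1$ is induced by a diffeomorphism.* For the even cohomology see [W], [J], [Z]. The action on $H^3$ is then corrected by means of the splitting $M=M_0\# r(S^3\times S^3)$ of [W], since every element of $Sp(2r,\mathbb Z)$ is induced by a diffeomorphism of $r(S^3\times S^3)$ fixed on a disc [Kr].

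**(F2)** *The rational genus 0 Gromov–Witten invariants $\langle\gamma_1,\dots,\gamma_s\rangle_d$, $d\in H_2(X;\mathbb Z)$, are preserved by symplectic equivalences. For projective $X$ they are integrals over an algebraic cycle on the space of stable maps* [LT], [Si]. On an open set where the maps are unobstructed, this cycle is the fundamental class.

Let $X$ be a projective $n$-fold with $h^{2,0}=h^{3,0}=0$. The Hodge decomposition defines a complex structure $I$ on $H^3(X;\mathbb R)$, and hence the intermediate Jacobian $J(X)=H^3(X;\mathbb R)/H^3(X;\mathbb Z)$. Put
$$
\psi(\alpha,\beta)=\int_X\alpha\,\beta\,c_{n-3}(X),\qquad \alpha,\beta\in H^3(X;\mathbb Q). \tag{1}
$$
We call $X$ *definite* if the quadratic form $\psi(\alpha,I\alpha)$ is definite. For $y$ in the subring generated by $H^2(X;\mathbb Q)$ and for $d\in H_2(X;\mathbb Z)$, consider the bilinear forms
$$
\int_X\alpha\,\beta\,y,\qquad\qquad \langle\alpha y,\beta\rangle_d . \tag{2}
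$$
If $X$ is definite, each of them equals $\psi(R\alpha,\beta)$ for a unique operator $R$. Denote by $\mathcal A(X)\subset\operatorname{End}H^3(X;\mathbb Q)$ the unital algebra generated by these operators.

Our results are the following.

**Theorem 1.** *Let $A$ be a complex abelian variety of CM type and let $n\ge 13$. There is a rational projective manifold $X$ of dimension $n$, with torsion-free homology, such that for all $\sigma,\tau\in\operatorname{Aut}\mathbb C$:*

1. *there is a diffeomorphism $X\to X^\sigma$ which preserves the Chern classes and takes the class of every divisor $D$ to the class of $D^\sigma$;*
2. *for every embedding $X\subset\mathbb{CP}^r$ with $r>2n$, the submanifolds $X$ and $X^\sigma$ are smoothly isotopic;*
3. *if $X^\sigma$ and $X^\tau$ are symplectically equivalent, then $A^\sigma\cong A^\tau$.*

*In particular, if $A$ is an elliptic curve with complex multiplication and non-real $j$-invariant, then $X$ and $\overline X$ are smoothly isotopic, but $(X,\omega)$ and $(X,-\omega)$ are not symplectically equivalent.*

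**Theorem 2.** *Let $X$ and $X'$ be definite of the same sign, and let $\varphi:X\to X'$ be a symplectic equivalence. Denote by $I'$ the complex structure on $H^3(X;\mathbb R)$ transported from $X'$ by $\varphi$. Then $I$ and $I'$ commute with $\mathcal A(X)$. If $a\in\mathcal A(X)$ has no multiple eigenvalues on its image, then $I'=I$ on this image.*

**Theorem 3.** *For every $s$ there is a simply connected projective threefold over $\overline{\mathbb Q}$ with $s$ conjugates which are pairwise symplectically inequivalent, although any two of them are related by a diffeomorphism preserving the Chern classes and an ample class.*

An example for the last statement of Theorem 1 is $A=\mathbb C/(\mathbb Z+\mathbb Z\frac{1+\sqrt{-23}}4)$. We do not settle the corresponding questions for surfaces and plane cuspidal curves; see [Ca], [AAK] for what is known about canonical symplectic structures of surfaces. Nor do we know whether the dimension in Theorem 1 can be lowered to 3.

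Theorem 1 is deduced from Theorem 2. The idea of recording an endomorphism of an abelian variety in the cohomology of another variety is due to Voisin [V], and it was applied to conjugate varieties by Charles [Ch] and Schreieder [Sr]. Here we record it in two parts. The part seen by the cohomology ring is the same for all conjugates, and the other part is seen only by holomorphic spheres. Theorem 3 combines Ruan's method with results of Shimada [Sh] and Schütt [Sc] on singular K3 surfaces.

*Proof.* We begin with Theorem 2. Since $h^{2,0}=0$, every homogeneous $y$ in (2) has type $(p,p)$. By (F2), the forms (1) and (2) are integrals over algebraic cycles. So they vanish when $\alpha$ and $\beta$ are both of type $(2,1)$ or both of type $(1,2)$; that is, they are $I$-invariant. The same holds on $X'$. The map $\varphi^*$ preserves the orientation, the Chern classes and the Gromov–Witten invariants, so it carries the forms (1), (2) of $X'$ onto those of $X$. Hence these forms are also $I'$-invariant, and both $I$ and $I'$ commute with $\mathcal A(X)$.

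On the image of $a$, the operators $I$ and $I'$ commute with an operator having simple eigenvalues. Therefore they commute with each other, and $(II')^2=1$. If $II'\alpha=\alpha$ for a real $\alpha\neq0$, then $I'\alpha=-I\alpha$. This is impossible, because $\psi(\alpha,I\alpha)$ and $\psi(\alpha,I'\alpha)$ are nonzero and have the same sign. Thus $II'=-1$, that is, $I'=I$. Theorem 2 is proved.

For Theorem 1 we need two lemmas. The first is a standard monodromy argument (compare [CvG]), and the second is a stable form of Witt's theorem.

**Lemma 1.** *There is a smooth curve $C$ such that $A$ is the largest abelian subvariety of CM type in $J(C)=\operatorname{Pic}^0C$.*

If $\dim A=1$, take $C=A$. Otherwise let $\Sigma$ be a smooth complete intersection surface in the dual variety of $A$ (the dual variety itself if $\dim A=2$), and let $C_t$ be a Lefschetz pencil on $\Sigma$. By the Lefschetz theorem, $A\subset J(C_t)$. The complementary subvariety $K_t$ corresponds to the vanishing cohomology.

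There are countably many abelian varieties $A'$ of CM type. For each of them there are countably many flat homomorphisms $\lambda:H_1(A';\mathbb Z)\to H_1(K_t;\mathbb Z)$ over the universal covering of the set of smooth members of the pencil. Each $\lambda$ is complex linear either for a discrete set of $t$ or for all $t$. In the latter case its monodromy translates are elements of $\operatorname{Hom}(A',K_t)$ of one and the same norm, so they are finite in number. Then a power of each Picard–Lefschetz transvection fixes $\lambda$. Hence the image of $\lambda$ is orthogonal to all vanishing cycles, and $\lambda=0$. So any $t$ outside a countable set will do.

**Lemma 2.** *Let $L$ and $L_0$ be unimodular alternating lattices, and let $M$ be a free abelian group with $\operatorname{rk}L_0=2\operatorname{rk}M$. If two split injections $\Theta,\Theta':M\to L$ induce the same form on $M$, then they differ by an isometry of $L\oplus L_0$.*

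Indeed, let $m_i$ be a basis of $M$. Choose $y_j\in L$ with $(\Theta m_i,y_j)=\delta_{ij}$. Any alternating integer matrix of size $\operatorname{rk}M$ is the Gram matrix of some vectors of $L_0$, so we can choose $w_j\in L_0$ with $(w_i,w_j)=-(y_i,y_j)$. The vectors $\Theta m_i$ and $y_j+w_j$ span a unimodular sublattice whose Gram matrix depends only on the form induced on $M$. Its orthogonal complement is unimodular and alternating, and hence is determined by its rank. Doing the same for $\Theta'$ gives the isometry.

Now fix $C$ as in Lemma 1, and let $g$ be its genus. Put $H=H^1(C;\mathbb Z)$, with the intersection form $(\ ,\ )$. Endomorphisms of $J(C)$ act on $H$, and we write $*$ for the adjoint, which is the Rosati involution.

A commutative semisimple subalgebra of $\operatorname{End}(A)\otimes\mathbb Q$ of dimension $2\dim A$ has an invertible generator, and its eigenvalues on $H_1(A;\mathbb C)$ are simple. Extend it by zero on the complement of $A$ in $J(C)$, and call the result $a$. The algebra $\mathbb Q[a^*a]$ is a product of totally real fields. For a large integer $\mu$, the element $\mu-2a^*a$ is totally positive, so by Siegel's theorem [Sg] it is a sum of four squares in this algebra. After clearing denominators we have $a,b_1,\dots,b_4\in\operatorname{End}J(C)$ with $b_l^*=b_l$ and
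$$
2a^*a+b_1^2+\dots+b_4^2=\mu\in\mathbb Z .
$$
Let $\Theta=(\theta_{ij}):H^{\oplus2}\to H^{\oplus13}$ be the matrix with rows
$$
(1,0),\ \ (0,1),\ \ (1,1),\ \ (1,a),\ \ (1,-a),\ \ (0,b_1),\dots,(0,b_4),
$$
followed by four zero rows. It is a split injection, and
$$
\Theta^*\Theta=\begin{pmatrix}4&1\\1&\mu+2\end{pmatrix}. \tag{3}
$$
The entries of $\Theta\Theta^*$ in the positions $(1,4)$, $(4,2)$, $(2,3)$, $(3,1)$ are $1,a,1,1$. So, if $P_i$ is the projection of $H^{\oplus 13}$ onto its $i$-th summand, then
$$
P_1\,\Theta\Theta^*\,P_4\,\Theta\Theta^*\,P_2\,\Theta\Theta^*\,P_3\,\Theta\Theta^*\,P_1=aP_1. \tag{4}
$$
Thus $a$ cannot be read off from (3), but it can be recovered from $\Theta$ together with the $P_i$.

Let $W$ be the blow-up of $\mathbb{CP}^3$ along 13 disjoint copies of $C$, with exceptional divisors $p_i:D_i\to C$. The Gysin maps of the $D_i$ identify $H^3(W;\mathbb Z)$ with $H^{\oplus13}$, compatibly with the Hodge structures, and the intersection form becomes $-(\ ,\ )$; see [CG]. There is no other odd cohomology. The even rational cohomology is generated by divisors, and the Euler characteristic is $e(W)=30-26g\ne0$. Put $B=W\times W$. Then
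$$
H^{\rm ev}(B)=\big(H^{\rm ev}(W)\otimes H^{\rm ev}(W)\big)\oplus\big(H^3(W)\otimes H^3(W)\big).
$$
We call the two components of a class its *even* and *odd* parts. Odd parts occur only in degree 6.

Every endomorphism of $J(C)$ is induced by a divisor on $C\times C$, which can be made effective by adding fibers of the two projections. Choose effective divisors $\Gamma_{ij}$ with $\int_{\Gamma_{ij}}u\times v=(u,\theta_{ij}v)$ for $u,v\in H$. For $j=1,2$, let $Z_j\subset W\times C$ be the disjoint union of the preimages of the $\Gamma_{ij}$ in the $D_i\times C$. It is a local complete intersection of codimension 2.

The kernel of a surjection from a sum of line bundles onto the ideal sheaf of $Z_j$ is therefore locally free. Twist this kernel by a line bundle $\mathcal L_j$ so that it becomes globally generated. A globally generated bundle of rank greater than 4 on a fourfold has a nowhere vanishing section. So, by dividing by a trivial subbundle or adding a trivial summand, we obtain a globally generated bundle $Q_j$ of rank 4 on $W\times C$ with
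$$
[Q_j]=[\mathcal O_{Z_j}\otimes\mathcal L_j]+(\text{an integer combination of line bundles})
$$
in K-theory. Put $N=n-5\ge8$. Then $N$ general sections generate $Q_j$.

Pull $Q_j$ back to the divisor $W\times D_j\subset B$ and extend it by zero to a sheaf $\widetilde Q_j$. The two divisors are disjoint, so we get an exact sequence
$$
0\to V\to\mathcal O_B^{\,N}\to\widetilde Q_1\oplus\widetilde Q_2\to0 .
$$
The sheaf $V$ is locally free of rank $N$, and it is trivial over $W\times U$, where $U=W\setminus(D_1\cup D_2)$. We define
$$
\pi:X=\mathbb P(V)\to B,\qquad \xi=c_1(\mathcal O_X(1)),
$$
where $\mathbb P(V)$ is the bundle of lines in $V$. This is a rational $n$-fold with torsion-free homology. We have $H^3(X;\mathbb Z)=H^3(W)\oplus H^3(W)=H^{\oplus26}$ and $J(X)=J(C)^{26}$.

Let us compute the odd part of $\operatorname{ch}V$. Since $H^1(W,\mathcal O)=0$, line bundles on $W\times C$ are external products, and they contribute only to the even part. The preimage $Z\subset B$ of $Z_1\sqcup Z_2$ has codimension 3. Hence the odd part of $\operatorname{ch}V$ is that of $-[Z]$. The class in $H^3(W)$ with components $u_i$ restricts to $D_i$ as $p_i^*u_i\cdot c_1(\mathcal O(D_i))$, and $\mathcal O(D_i)$ has degree $-1$ on the fibers of $p_i$. So for $u,v\in H^{\oplus13}$,
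$$
\int_B(u\times v)\operatorname{ch}_3V=-\sum_{i,j}\int_{\Gamma_{ij}}u_i\times v_j=-\big(u,\Theta(v_1,v_2)\big). \tag{5}
$$

The conjugate $X^\sigma$ is obtained by the same construction from $C^\sigma$, $a^\sigma$ and the $b_l^\sigma$. In particular, $\Theta^\sigma$ satisfies (3) with the same $\mu$. Put $H'=H^1(C^\sigma;\mathbb Z)$ and choose any isometry $\gamma:H\to H'$. By (3), the split injections $\gamma^{\oplus13}\Theta$ and $\Theta^\sigma\gamma^{\oplus2}$ induce the same form on $H^{\oplus2}$. Their images lie in the first nine summands. Lemma 2, with $L_0=H'^{\,\oplus4}$, gives an isometry
$$
G:H^{\oplus13}\to H'^{\,\oplus13},\qquad G\,\Theta=\Theta^\sigma\gamma^{\oplus2}. \tag{6}
$$

Intersection numbers of divisors and Chern classes are invariant under $\sigma$. By (F1), there are diffeomorphisms $f_1,f_2:W\to W^\sigma$ which take each divisor class to its conjugate and act on $H^3$ as $G$ and as $\gamma^{\oplus13}$, respectively. They preserve the Chern classes, since these are determined by their intersection numbers with divisors. Let $f=f_1\times f_2$.

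The even part of $\operatorname{ch}V$ is also determined by its intersection numbers with products of divisors. So $f^*\operatorname{ch}V^\sigma$ and $\operatorname{ch}V$ have the same even part. By (5) and (6), they have the same odd part. The cohomology of $B$ is torsion-free, so the Chern character is injective on $K(B)$, and $f^*V^\sigma$ is stably isomorphic to $V$. Since $N>\dim_{\mathbb C}B$, the two bundles are isomorphic as smooth complex vector bundles.

Projectivizing this isomorphism, we obtain a diffeomorphism $X\to X^\sigma$ which covers $f$ and preserves $\xi$ and the complex vertical tangent bundle $T_\pi$. This proves statement 1.

For $X\subset\mathbb{CP}^r$, we now have two embeddings of the same $2n$-dimensional real manifold which pull back the hyperplane class to the same class. They are homotopic. As $2r\ge 2\cdot2n+2$, they are isotopic by Whitney's theorem. This proves statement 2.

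To prove statement 3, we compute $\psi$ and some elements of $\mathcal A(X)$. The bundle $T_\pi$ has rank $N-1$, so $\pi_*c_l(T_\pi)$ equals $N$ for $l=N-1$ and vanishes for all other $l$. Since $n-3=N+2$, we get $\pi_*c_{n-3}(X)=Nc_3(B)$. Consequently
$$
\psi=-N\,e(W)\,(\ ,\ )\quad\text{on } H^{\oplus26}. \tag{7}
$$
Thus $X$ and all its conjugates are definite of the same sign, and $\psi$ is a fixed multiple of the principal polarization of $J(C)^{26}$.

Take $y=h^3\xi^{N-1}$, where $h$ is the hyperplane class on the second factor of $B$. Over $W\times U$ we have $X=W\times U\times\mathbb{CP}^{N-1}$, and $y$ is dual to a slice $W\times\{w\}\times\{z\}$. Let $d_i$ be the class of a fiber of $p_i$ in this slice.

A stable map of class $d_i$ has constant projection to the second factor of $B$. If this constant lies in $U$, then the projection to $\mathbb{CP}^{N-1}$ is constant too, and the map is an isomorphism onto a fiber of $p_i$. Its normal bundle is $\mathcal O(-1)\oplus\mathcal O^{n-2}$, so it is unobstructed. Hence the part over $U$ of the space of two-pointed stable maps is
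$$
(D_i\times_CD_i)\times U\times\mathbb{CP}^{N-1},
$$
and the condition $y$ cuts out $D_i\times_CD_i$ transversally. If $\alpha,\beta$ have components $u,v$ in the first copy of $H^3(W)$, then
$$
\langle\alpha y,\beta\rangle_{d_i}=\int_{D_i\times_CD_i}\alpha\times\beta=(u_i,v_i).
$$
By (7), the projections $P_1,\dots,P_{13}$, extended by zero on the second copy of $H^3(W)$, belong to $\mathcal A(X)$. Let $P$ be their sum.

Next, let $R\in\mathcal A(X)$ be the operator of the form $\int_X\alpha\beta\,\xi^{N+2}$. It is self-adjoint. The class $\pi_*\xi^{N+2}$ equals $-c_3(V)+2c_1(V)c_2(V)-c_1(V)^3$, and its odd part is that of $-2\operatorname{ch}_3V$. Only the odd part pairs the two copies of $H^3(W)$ with each other. By (5), the blocks $PR(1-P)$ and $(1-P)RP$ are nonzero multiples of $\Theta$ and $\Theta^*$. So $\Theta\Theta^*\in\mathcal A(X)$, and by (4),
$$
aP_1\in\mathcal A(X).
$$

Suppose that $X$ is symplectically equivalent to $X^\sigma$. By Theorem 2, the complex structure $I'$ commutes with $P_1$. So the first summand $H$, with the structure $I'$, defines an abelian subvariety $J_1$ of $J(X^\sigma)=J(C^\sigma)^{26}$. It has dimension $g$, and by (7) the principal polarization induces a principal polarization on it. A principally polarized abelian variety has a unique decomposition into indecomposable factors, and the Jacobian of a smooth curve is indecomposable [CG, §3]. Therefore $J_1\cong J(C^\sigma)$.

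The image of $aP_1$ is the subspace $H_1(A;\mathbb Q)\subset H\otimes\mathbb Q$, and the eigenvalues of $a$ on it are simple. By Theorem 2, $I'=I$ on this subspace. So $A$ is an abelian subvariety of $J_1\cong J(C^\sigma)$. By Lemma 1, the largest subvariety of CM type in $J(C^\sigma)$ is $A^\sigma$. Hence $A\subset A^\sigma$, and the two are equal because they have the same dimension. Applying this to $X^\tau$ in place of $X$ gives statement 3. Theorem 1 is proved.

It remains to prove Theorem 3. Let $S_0$ be a K3 surface of Picard number 20. It is defined over $\overline{\mathbb Q}$, and its transcendental lattice $T$ is even, positive definite and of rank 2. Every such lattice occurs. By [Sc, Theorem 15] (see also [Sh]), the transcendental lattices of the conjugates of $S_0$ run through the whole genus of $T$. If $\det T=p$ is a prime congruent to 3 modulo 4, this genus contains $(h(-p)+1)/2$ isometry classes, where $h(-p)$ is the class number. This number is unbounded.

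Working over $\overline{\mathbb Q}$, let $S$ be the blow-up of $S_0$ at four points, with exceptional curves $e_1,\dots,e_4$ and canonical class $K=\sum e_j$. Choose smooth curves $C_1,\dots,C_{20}\subset S_0$ which avoid these points and form a basis of $NS(S_0)\otimes\mathbb Q$. Let $Y$ be the blow-up of $S\times\mathbb{CP}^1$ along the curves $C_i\times\{t_i\}$, where the $t_i$ are distinct, and let $E_i$ be the exceptional divisors. The threefold $Y$ is simply connected and has torsion-free homology.

Write $\eta$ for the class of $S\times\{\mathrm{pt}\}$. For $x=y+t\eta+\sum k_iE_i$ with $y\in H^2(S;\mathbb Z)$, we have
$$
\begin{gathered}
x^3=3t\,y^2-3\sum k_i^2\,(y\cdot C_i)-\sum k_i^3\,C_i^2,\\
c_1(Y)=-K+2\eta-\sum E_i,\qquad c_2(Y)\cdot x=28t-2K\cdot y+\sum y\cdot C_i .
\end{gathered} \tag{8}
$$

The primitive sublattice $NS(S_0)\oplus\mathbb ZK$ of $H^2(S;\mathbb Z)$ is identified by $\sigma$ with the corresponding sublattice for $S^\sigma$. The orthogonal complements are $T\oplus A_3(-1)$ and $T(S_0^\sigma)\oplus A_3(-1)$. The identification induces an isomorphism of their discriminant quadratic forms. Both complements are even of signature $(2,3)$, and their discriminant groups have at most three generators.

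An even indefinite lattice whose rank exceeds the number of these generators by at least 2 is determined by its signature and discriminant form, and every automorphism of this form lifts to an isometry [N, Corollary 1.9.4 and Theorem 1.14.2]. Hence the identification extends to an isometry $H^2(S;\mathbb Z)\to H^2(S^\sigma;\mathbb Z)$.

Extend this isometry to $H^2(Y;\mathbb Z)$ by $\eta\mapsto\eta$ and $E_i\mapsto E_i^\sigma$. By (8), it preserves the cubic form and the Chern classes, and hence $w_2$ and $p_1$. Also $b_3(Y)=b_3(Y^\sigma)$. By (F1), it is induced by a diffeomorphism $Y\to Y^\sigma$. The span of $NS(S_0)$, $K$, $\eta$ and the $E_i$ contains an ample class, and the diffeomorphism takes it to its conjugate.

Finally, we recover $T$ from the symplectic structure. Let $\Lambda\subset H^2(Y;\mathbb Z)$ consist of the classes which vanish on every $d$ having a nonzero genus 0 Gromov–Witten invariant. Such $d$ are algebraic, so $T\subset\Lambda$.

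The fibers of each $E_i$ form a complete unobstructed moduli space, and so do the curves $e_j\times\{t\}$. These spaces sweep out the divisors $E_i$ and $e_j\times\mathbb{CP}^1$, so their one-point invariants are nonzero. Through a general point there passes exactly one stable map in the class of $\{\mathrm{pt}\}\times\mathbb{CP}^1$, and its normal bundle is trivial. So this class also has a nonzero invariant. It follows that $\Lambda\subset H^2(S_0;\mathbb Z)$.

For a nonzero $\alpha\in H^2(S_0;\mathbb Z)$, the quadratic form
$$
x\mapsto\alpha\cdot x^2=2t\,(\alpha\cdot y)-\sum k_i^2\,(\alpha\cdot C_i)
$$
has rank $2+\#\{i:\alpha\cdot C_i\ne0\}$. Thus $T$ is the set of those $\alpha\in\Lambda$ for which this rank is at most 2. Its intersection form is $\frac12\,c_1(Y)\cdot\alpha^2$. By (F2), this description is preserved by symplectic equivalences. So conjugates of $Y$ with non-isometric lattices $T(S_0^\sigma)$ are symplectically inequivalent, and Theorem 3 follows. (The lattice $T$ does not change under complex conjugation, which is why Theorem 1 requires the odd cohomology.) ∎
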